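\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,dsfont,a4,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\xv}{\mathbf{x}}
\newcommand{\yv}{\mathbf{y}}
\newcommand{\uv}{\mathbf{u}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\db}{\bar\partial}
\newcommand{\one}{\mathds{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

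\title[Exclusion statistics of the anyon gas]{Haldane's exclusion principle for the ideal anyon gas in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the full many-body Hamiltonian of ideal anyons with statistics parameter $0<\alpha\leq1$, in a constant magnetic field that opposes their flux. We prove that in the thermodynamic limit the pressure and the density are those of Haldane--Wu fractional exclusion statistics, up to errors exponentially small in the ratio of field to temperature. The low-energy states are counted to leading exponential order by Haldane's formula, and the gas is incompressible at filling $1/\alpha$. For the proof we show that the Landau gap survives for every particle number, bound the number of excited states in a harmonic trap, and recover the homogeneous gas by inverting a local density approximation.
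\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

Identical particles in the plane may acquire any phase $e^{i\pi\alpha}$ under exchange. Such anyons can be represented as bosons carrying point fluxes $2\pi\alpha$. In a constant magnetic field of strength $B>0$ their Hamiltonian is
\begin{equation}\label{eq:H}
H_N:=\sum_{j=1}^N(-i\nabla_j+\bA_j)^2,\qquad
\bA_j:=-\frac B2\,\xv_j^\perp+\alpha\sum_{k\neq j}\frac{(\xv_j-\xv_k)^\perp}{|\xv_j-\xv_k|^2},
\end{equation}
with $(x^1,x^2)^\perp:=(-x^2,x^1)$. For an open set $\Omega\subseteq\R^2$, let $\cD_N(\Omega)$ be the space of smooth symmetric functions with compact support in $\Omega^N$, away from the set where two particles coincide. As usual for ideal anyons, $H_N^\Omega$ is the Friedrichs extension of \eqref{eq:H} from $\cD_N(\Omega)$. We assume throughout that
$$0<\alpha\leq1 ,$$
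so that the external field opposes the attached fluxes. The value $\alpha=1$ gives free fermions. By complex conjugation, every non-bosonic exchange phase is covered for one orientation of the field.

For bosons and fermions, the exchange phase determines how many particles fit in a one-body level. The lowest Landau level over $\Omega$ has about
\begin{equation}\label{eq:M}
M=M(\Omega):=\frac{B|\Omega|}{2\pi}
\end{equation}
orbitals, and the number of ways to put $N$ particles in it is
\begin{equation}\label{eq:Haldane}
\binom{M+(1-\alpha)(N-1)}{N},
\end{equation}
with $\alpha=0$ or $\alpha=1$. Haldane~\cite{Hal91} proposed to take \eqref{eq:Haldane} at intermediate $\alpha$ as the definition of a fractional \emph{exclusion} statistics. Wu~\cite{Wu94} found the corresponding mean occupation $\nu$ of an orbital at fugacity $e^\gamma$:
\begin{equation}\label{eq:Wu}
\nu=\frac1{w+\alpha},\qquad w^\alpha(1+w)^{1-\alpha}=e^{-\gamma}.
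\end{equation}
Whether fractional exchange statistics leads to fractional exclusion statistics is a basic question about anyons. Making the connection rigorous has remained open; see the review~\cite{Lun23}.

The main evidence is a computation by Dasni\`eres de Veigy and Ouvry~\cite{DO94} (see also \cite{Wu94,Ouv07,Ouv26}). Identify $\xv_j$ with $z_j\in\C$. In the whole plane, \eqref{eq:H} has the ground states~\cite{DLST92}
\begin{equation}\label{eq:LLL}
\Psi=f(z_1,\dots,z_N)\prod_{j<k}|z_j-z_k|^\alpha\, e^{-B\sum_j|z_j|^2/4},\qquad f\text{ a symmetric polynomial},
\end{equation}
of energy $NB$. After a dilation, those with homogeneous $f$ remain eigenstates in a harmonic trap. Summing over them and then removing the trap gives the equation of state
\begin{equation}\label{eq:DO}
\frac pT=\frac B{2\pi}\log\Big(1+\frac{\nu}{1-\alpha\nu}\Big),\qquad \nu=\frac NM,
\end{equation}
which is the one that follows from \eqref{eq:Haldane}.

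Two steps of this computation are assumptions. First, all other eigenstates are discarded. Most of them are unknown for $N\geq3$, and to our knowledge no gap above \eqref{eq:LLL} has been proved uniformly in $N$. A gap would also not suffice, since at any temperature $T>0$ the excitation energy is proportional to $N$. Second, the trap is traded for a box by a formal rule on the cluster coefficients.

The rigorous results on exclusion for anyons that we know of are local exclusion principles and Hardy or Lieb--Thirring inequalities \cite{LS13a,LL18,LSe18,LQ20}. In particular, Lundholm and Seiringer~\cite{LSe18} proved that at $B=0$ the energy is comparable to $\alpha$ times that of fermions. These bounds hold up to constant factors, and they give neither the maximal filling nor the number of states. In the Laughlin phase, that is, for functions already assumed to be of the type \eqref{eq:LLL} with an integer exponent, a sharp density bound is due to Lieb, Rougerie and Yngvason~\cite{LRY19}.

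\medskip

Here we derive \eqref{eq:Haldane} (to leading exponential order), \eqref{eq:Wu} and \eqref{eq:DO} from the Hamiltonian~\eqref{eq:H}. No projection is made, $\alpha$ is fixed, and the thermodynamic limit is taken before $T/B\to0$.

Our starting point is the method of Correggi, Lundholm and Rougerie~\cite{CLR17} for the average-field functional. Inside a cell, the vector potential created by the rest of the gas is a pure gauge. Cells therefore decouple, and once boundary conditions are shown not to matter, a local density approximation follows. In \cite{CLR17} this expresses the trapped gas through an unknown constant of the homogeneous gas. We carry out the scheme for the many-body Gibbs state and use it in the opposite direction, as is done in the analysis of cold-atom experiments~\cite{HZ10}. The trap is the case we can compute, and it determines the homogeneous gas. Since the approximation is quantitative, the trap need only hold $e^{cB/T}$ particles, with $c$ small. For such particle numbers we prove that the states \eqref{eq:LLL} dominate the partition function.

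Several other ideas are borrowed. The many-body form of the gauge argument is from \cite{LS13b,LSe18}. To create Dirichlet walls we let a homeomorphism of the plane act on wave functions, in the spirit of \cite{GMS81}, and average over the position of the walls as in~\cite{CLY88}. Excited states are counted by iterating H\"ormander's $\db$-inequality~\cite{Hor65}. Related arguments for real log-concave measures appear in \cite{CFM04,BJ21}.

\medskip

Section~\ref{sec:results} contains the statements. The homogeneous and trapped gases are studied in Sections~\ref{sec:hom} and~\ref{sec:trap}, and compared in Section~\ref{sec:lda}. Appendix~\ref{sec:app} proves the form of H\"ormander's inequality that we use.

\section{Main results}\label{sec:results}

We measure energies from the lowest Landau level, in units of the cyclotron energy $2B$. At temperature $T$ and chemical potential $\mu$ we set
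$$
K_N^\Omega:=\frac{H_N^\Omega-NB}{2B},\qquad \beta:=\frac{2B}T,\qquad \gamma:=\frac{\mu-B}T .
$$
Then $K_N^\Omega\geq0$ (see \eqref{eq:dbar form}), and the grand-canonical partition function is
$$
\Xi(\Omega,\beta,\gamma):=\sum_{N\geq0}e^{\gamma N}\Tr e^{-\beta K_N^\Omega},
$$
where the term $N=0$ equals $1$.

\subsection{Exclusion statistics of the homogeneous gas}

A \emph{van Hove sequence} consists of bounded open sets with $|\Omega_n|\to\infty$ such that, for each $r>0$, the $r$-neighborhood of $\partial\Omega_n$ has area $o(|\Omega_n|)$.

\begin{theorem}[\textbf{Thermodynamic limit of the pressure}]\label{thm:limit}\mbox{}\\
For all $\beta>0$ and $\gamma\in\R$, the limit
$$
P(\beta,\gamma):=\lim_{n\to\infty}\frac{\log\Xi(\Omega_n,\beta,\gamma)}{M(\Omega_n)}
$$
exists, is finite, and is the same for all van Hove sequences. The function $P$ is convex.
\end{theorem}

The physical pressure is $p=BTP/2\pi$. The filling factor, or number of particles per flux quantum, lies between the one-sided derivatives $\partial^\pm_\gamma P$. Let $s(\gamma)>0$ be the unique solution of
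\begin{equation}\label{eq:s}
\gamma=\alpha s+\log(1-e^{-s}).
\end{equation}
Setting $w=(e^s-1)^{-1}$, one checks that $\nu=s'(\gamma)$ is Wu's distribution \eqref{eq:Wu}, and that $s$ equals the logarithm in~\eqref{eq:DO}. Our main result is the following.

\begin{theorem}[\textbf{Haldane--Wu equation of state}]\label{thm:main}\mbox{}\\
Let $0<\alpha\leq1$ and $0<\kappa<1$. There is a constant $C=C(\alpha,\kappa)$ such that
\begin{equation}\label{eq:main}
\big|P(\beta,\gamma)-s(\gamma)\big|+\big|\partial_\gamma^\pm P(\beta,\gamma)-s'(\gamma)\big|\leq Ce^{-\kappa\beta/250}
\end{equation}
for all $\beta\geq1$ and all $\gamma\leq(1-\kappa)\alpha\beta$.
\end{theorem}

\begin{remark}[Incompressibility]\mbox{}\\
The theorem covers all chemical potentials $\mu<B+2\alpha B$. Since $s'(\gamma)\to1/\alpha$ as $\gamma\to\infty$, the density tends to $B/(2\pi\alpha)$ as $T\to0$ on the whole interval $B<\mu<B+2\alpha B$. The gas thus has a plateau at filling $1/\alpha$, whether or not $\alpha$ is rational. For $\alpha=1$ the interval ends at the second Landau level and is optimal. We do not claim that it is optimal for $\alpha<1$, and we have not optimized the rate in~\eqref{eq:main}.
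\hfill$\diamond$
\end{remark}

We next turn to Haldane's formula itself. As $M\to\infty$ with $N/M\to\nu<1/\alpha$, the logarithm of \eqref{eq:Haldane} is asymptotic to $M\sigma(\nu)$, where
$$
\sigma(\nu):=\big(1+(1-\alpha)\nu\big)\log\big(1+(1-\alpha)\nu\big)-\nu\log\nu-(1-\alpha\nu)\log(1-\alpha\nu).
$$
We put $\sigma(1/\alpha)=0$ by continuity. Let $Q_L$ be the open square of side $L$ centered at the origin. Denote by $\cN(N,L,E)$ the number of eigenvalues of $K_N^{Q_L}$ in $[0,E]$, counted with multiplicity.

\begin{theorem}[\textbf{Exclusion principle and number of states}]\label{thm:count}\mbox{}\\
Let $0<\alpha\leq1$ and $M=M(Q_L)$. For every $N\geq1$ and $L>0$,
\begin{equation}\label{eq:Pauli}
H_N^{Q_L}\geq NB+2B\,(\alpha N-M)_+ .
\end{equation}
If $L\to\infty$ and $N/M\to\nu\in(0,1/\alpha]$, then
\begin{equation}\label{eq:count}
\lim_{\lambda\downarrow0}\liminf_{L\to\infty}\frac{\log\cN(N,L,\lambda N)}M
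=\lim_{\lambda\downarrow0}\limsup_{L\to\infty}\frac{\log\cN(N,L,\lambda N)}M=\sigma(\nu).
\end{equation}
In particular, at filling $\nu>0$ the ground-state energy per particle tends to $B$ if and only if $\nu\leq1/\alpha$.
\end{theorem}

\subsection{The lowest Landau level of the trapped gas}

A dilation changes $B$ and preserves $M$ and the spectrum of $K_N$. From now on we therefore take
$$B=2,\qquad\text{so that}\qquad M(\Omega)=|\Omega|/\pi .$$
We write $K_N=K_N^{\R^2}$ and $X=(\xv_1,\dots,\xv_N)$. For $\beta,\eps>0$ and $q:=e^{-\eps}$, define
\begin{equation}\label{eq:Z}
Z_N(\beta,\eps):=\Tr\exp\Big(-\beta K_N-\eps\Big(1+\frac\eps\beta\Big)|X|^2\Big),\qquad
Z_N^0(\eps):=\frac{q^{N+\alpha N(N-1)/2}}{\prod_{j=1}^N(1-q^j)} .
\end{equation}
The second quantity is the sum over lowest Landau level states used in~\cite{DO94}.

\begin{theorem}[\textbf{Landau gap and dominance of the lowest level}]\label{thm:trap}\mbox{}\\
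Let $0<\alpha\leq1$ and $N\geq1$. The kernel of $K_N$ is the closed span of the functions \eqref{eq:LLL}, and the rest of the spectrum has infimum $1$. Moreover $Z_N(\beta,\eps)\geq Z_N^0(\eps)$ for all $\beta,\eps>0$, and
\begin{equation}\label{eq:trap}
Z_N(\beta,\eps)\leq\frac{Z_N^0(\eps)}{1-\theta}\qquad\text{whenever}\qquad\theta:=\frac{Ne^{\eps N-\beta}}{1-e^{-\eps}}<1 .
\end{equation}
\end{theorem}

\begin{remark}[Orientation of the field]\mbox{}\\
In the original units, the gap of $H_N$ is exactly $2B$ for all $N$. Reversing the field amounts to replacing $\alpha$ by $2-\alpha$. For $1<\alpha<2$ the operator $K_2$ has the eigenvalue $2-\alpha$, so Theorem~\ref{thm:trap} fails there. We prove nothing about the equation of state in that range.
\hfill$\diamond$
\end{remark}

\section{Proofs for the homogeneous gas}\label{sec:hom}

In this section we compare a large system with independent Dirichlet cells, from both sides. We write $K[\Psi]$ for the quadratic form of an operator $K$. Let
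$$
\Delta:=\prod_{j<k}(z_j-z_k),\qquad W:=\tfrac12|X|^2-\alpha\log|\Delta|,\qquad \db_j:=\partial/\partial\bar z_j .
$$
Then $\bA_j=-\nabla_j^\perp W$. Away from $\{\Delta=0\}$, the components of $D_j:=-i\nabla_j+\bA_j$ satisfy $D_j^1+iD_j^2=-2ie^{-W}\db_je^W$ and $[D_j^1,D_j^2]=2i$. Hence
\begin{equation}\label{eq:dbar form}
K_N[\Psi]=\frac14\sum_{j=1}^N\|D_j\Psi\|^2-\frac N2\|\Psi\|^2=\sum_{j=1}^N\int\big|\db_j(e^W\Psi)\big|^2e^{-2W},\qquad\Psi\in\cD_N(\R^2).
\end{equation}

\subsection{Toolbox}

The first lemma is the gauge argument of \cite{LS13b,CLR17,LSe18}.

\begin{lemma}[\textbf{Decoupling of cells}]\label{lem:gauge}\mbox{}\\
Let $\Omega$ be a finite or countable union of disjoint open squares $Q^{(i)}$. On the subspace with $n_i$ particles in $Q^{(i)}$ for each $i$, the operator $K_N^\Omega$ is unitarily equivalent to $\sum_iK_{n_i}^{Q^{(i)}}$, acting on the tensor product. The spectrum of $K_n^Q$ depends on the square $Q$ only through its side length.
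\end{lemma}

\begin{proof}
A symmetric function in this subspace is determined by its restriction to $\prod_i(Q^{(i)})^{n_i}$. For $i<i'$ the set $Q^{(i)}-Q^{(i')}$ is convex and does not contain $0$, so it carries a smooth branch of $\arg$. Multiply the restriction by
$$\exp\Big(i\alpha\sum\arg(\xv_j-\xv_k)\Big),$$
where the sum is over pairs of particles in different squares. This factor is symmetric within each square, and it removes from $\bA_j$ all terms that come from other squares. Moving a square changes the external potential by a gradient, which is gauged away as well.
\end{proof}

A localization with overlapping cut-off functions would leave fluxes of one cell inside the next, and Lemma~\ref{lem:gauge} would not apply. We push the particles away from the walls instead. For $\uv\in[0,\ell)^2$, let $\mathcal G_\uv$ be the family of open squares of side $\ell$ with corners in $\uv+\ell\Z^2$, and let $O_\uv$ be their union.

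\begin{lemma}[\textbf{Inserting Dirichlet walls}]\label{lem:walls}\mbox{}\\
There is a universal constant $C_0\geq1$ with the following property. Let $\ell\geq4C_0$ and $\delta:=C_0/\ell$. There are unitary operators $T_\uv$ on the symmetric functions in $L^2(\R^{2N})$ that preserve the number of particles in each square of $\mathcal G_\uv$, map $\cD_N(\R^2)$ into the form domain of $K_N^{O_\uv}$, and satisfy
\begin{equation}\label{eq:walls}
\frac1{\ell^2}\int_{[0,\ell)^2}K_N^{O_\uv}[T_\uv\Psi]\,\diff\uv\leq(1+\delta)K_N[\Psi]+\delta N\|\Psi\|^2,\qquad\Psi\in\cD_N(\R^2).
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1, construction.} Fix a smooth function $h$ on $[-1,1]$ with $h(t)=t^3$ near $0$, $h(t)=t$ near $\pm1$, and $h'(t)>0$ for $t\neq0$. Extend it by $h(t)=t$ on $[1,\ell-1]$ and by $h(t+\ell)=h(t)+\ell$. The map
$$\Phi(\xv):=\uv+\big(h(x^1-u^1),\,h(x^2-u^2)\big)$$
is a smooth homeomorphism of the plane and a diffeomorphism of each square of $\mathcal G_\uv$ onto itself. It is the identity outside the set $S_\uv$ of points at distance less than $1$ from the grid lines.

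Write $\Phi X=(\Phi(\xv_1),\dots,\Phi(\xv_N))$ and $X_t=(1-t)X+t\Phi X$. Since $h$ is strictly increasing, particles that are distinct in $X$ remain distinct in $X_t$ for $0\leq t\leq1$. With $\bA=(\bA_1,\dots,\bA_N)$, the functions
$$
\Theta(X):=\int_0^1\bA(X_t)\cdot\dot X_t\,\diff t,\qquad J(X):=\prod_j\det\Phi'(\xv_j)
$$
are therefore smooth and symmetric on $\{\Delta\neq0\}$. Set
$$T_\uv\Psi(X):=e^{i\Theta(X)}J(X)^{1/2}\,\Psi(\Phi X).$$
This operator is unitary and preserves the occupation numbers of the squares. Near $0$ we have $\sqrt{h'(t)}=\sqrt3\,|t|$. So for $\Psi\in\cD_N(\R^2)$ the function $T_\uv\Psi$ is Lipschitz, has compact support in $\{\Delta\neq0\}$, and vanishes when a particle lies on a grid line. It thus belongs to the form domain of $K_N^{O_\uv}$.

\medskip

{\bf Step 2, energy.} As a one-form on $\{\Delta\neq0\}$, the statistical part of $\bA$ is $\alpha\,\diff\arg\Delta$, which is closed. Hence $\diff\bA=-2\sum_j\diff x_j^1\wedge\diff x_j^2$. Differentiating $\Theta$ and integrating by parts in $t$ gives
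$$
\nabla_j\Theta(X)+\bA_j(X)=\Phi'(\xv_j)^T\bA_j(\Phi X)+\mathbf r_j,\qquad r_j^a=\int_0^1\diff\bA\big(\partial_{x_j^a}X_t,\dot X_t\big)\,\diff t .
$$
Only particle $j$ contributes to $\mathbf r_j$, so $|\mathbf r_j|\leq C\one_{S_\uv}(\xv_j)$. It follows that
$$
D_jT_\uv\Psi=e^{i\Theta}J^{1/2}\Big(\Phi'(\xv_j)^T(D_j\Psi)(\Phi X)+\big(\mathbf r_j-\tfrac i2\nabla_j\log J\big)\Psi(\Phi X)\Big).
$$
On $[-1,1]$ we have $|h''/h'|^2\leq C|h|^{-2/3}$. Changing variables to $Y=\Phi X$, we obtain
$$
\|D_jT_\uv\Psi\|^2\leq\int\big(1+C\one_{S_\uv}(\yv_j)\big)|D_j\Psi|^2+C\int v(\yv_j-\uv)|\Psi|^2,
$$
where
$$v(\yv):=\sum_{a=1,2}\dist(y^a,\ell\Z)^{-2/3}\,\one\big(\dist(y^a,\ell\Z)<1\big).$$
For fixed $\yv$, the averages of $\one_{S_\uv}(\yv)$ and of $v(\yv-\uv)$ over $\uv$ are at most $C/\ell$. Summing over $j$ and using the first equality in \eqref{eq:dbar form} gives~\eqref{eq:walls}.
\end{proof}

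For a continuous $U\geq0$, let $\Xi(\Omega,\beta,\gamma;U)$ be the partition function with $\beta K_N^\Omega$ replaced by $\beta K_N^\Omega+\sum_jU(\xv_j)$. We abbreviate
$$\Xi_\ell(\beta,\gamma):=\Xi(Q_\ell,\beta,\gamma),\qquad P_\ell:=\frac\pi{\ell^2}\log\Xi_\ell\geq0 .$$

\begin{corollary}[\textbf{Two-sided bound by cells}]\label{cor:cells}\mbox{}\\
For every $\ell>0$ and every $\uv$,
\begin{equation}\label{eq:cells low}
\Xi(\Omega,\beta,\gamma;U)\geq\prod_{Q\in\mathcal G_\uv,\ Q\subseteq\Omega}\Xi_\ell\big(\beta,\gamma-\sup\nolimits_QU\big),
\end{equation}
and this holds for each coefficient of the expansion in powers of $e^\gamma$. With $\ell$ and $\delta$ as in Lemma~\ref{lem:walls},
\begin{equation}\label{eq:cells up}
\Xi(\Omega,\beta,\gamma;U)\leq\sup_\uv\prod_{Q\in\mathcal G_\uv,\ Q\cap\Omega\neq\emptyset}\Xi_\ell\big((1-\delta)\beta,\gamma+\delta\beta-\inf\nolimits_QU\big).
\end{equation}
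\end{corollary}

\begin{proof}
The first bound follows, for each $N$, from the min-max principle and Lemma~\ref{lem:gauge}.

For the second, recall that $\Tr e^{-A}$ is the supremum of $\sum_ie^{-A[\Psi_i]}$ over finite orthonormal families in a form core of $A$. Let $U_\uv$ be the function equal to $\inf_QU$ on each $Q\in\mathcal G_\uv$. The operator $\sum_jU_\uv(\xv_j)$ commutes with $T_\uv$. For normalized $\Psi\in\cD_N(\Omega)$, \eqref{eq:walls} and the positivity of $K_N^{O_\uv}$ therefore give
\begin{multline*}
\Big(\beta K_N+\sum_jU(\xv_j)\Big)[\Psi]\\
\geq\frac1{\ell^2}\int_{[0,\ell)^2}\Big((1-\delta)\beta K_N^{O_\uv}+\sum_jU_\uv(\xv_j)\Big)[T_\uv\Psi]\,\diff\uv-\delta\beta N .
\end{multline*}
We apply Jensen's inequality to the exponential, and sum over an orthonormal family and over finitely many $N$. For each $\uv$ the functions $T_\uv\Psi_i$ are orthonormal, with all particles in squares that meet $\Omega$. Their contribution is at most the partition function of the union of these squares, which factorizes by Lemma~\ref{lem:gauge}.
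\end{proof}

We also need a rough bound on the fluctuations of the particle number in one cell.

\begin{lemma}[\textbf{A priori bounds in a cell}]\label{lem:apriori}\mbox{}\\
There is a universal $\ell_0$ such that, for $\ell\geq\ell_0$, $\Xi_\ell(\beta,\gamma)$ is finite for all $\beta>0$ and $\gamma\in\R$. If moreover $\beta\geq1$ and $\gamma\leq2\beta$, then
\begin{equation}\label{eq:variance}
\partial_\gamma^2\log\Xi_\ell\leq C_\alpha\,\ell^4\,\partial_\gamma\log\Xi_\ell .
\end{equation}
\end{lemma}

\begin{proof}
The Lieb--Thirring inequality of \cite{LSe18} states that, for $0\leq\alpha\leq1$ and without external field, the kinetic energy of a normalized state with one-body density $\varrho$ is at least $c\alpha\int\varrho^2$, with $c>0$ universal. For $n$ particles in $Q_\ell$ this is at least $c\alpha n^2/\ell^2$. On $Q_\ell$ the external potential satisfies $|\xv^\perp|^2\leq\ell^2/2$. Using $|a+b|^2\geq\frac12|a|^2-|b|^2$, we find for $\ell\geq2$
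$$E_n:=\inf\operatorname{spec}K_n^{Q_\ell}\geq\frac{c\alpha n^2}{8\ell^2}-n\ell^2 .$$
The diamagnetic inequality for Dirichlet semigroups (see e.g.~\cite{HS04}), applied on the open set $Q_\ell^n\cap\{\Delta\neq0\}$, gives $\Tr e^{-tH_n^{Q_\ell}}\leq(\ell^2/4\pi t)^n$. Thus
$$
\Tr e^{-\beta K_n^{Q_\ell}}\leq e^{-\beta E_n/2}\Tr e^{-\beta K_n^{Q_\ell}/2}\leq e^{-\beta E_n/2}\Big(\frac{2e^{\beta/4}\ell^2}{\pi\beta}\Big)^n ,
$$
and $\Xi_\ell$ is finite.

For $\beta\geq1$ the right side is at most $e^{-4\beta n}$ once $n>n_*:=C_\alpha\ell^4$. Put $p_n:=e^{\gamma n}\Tr e^{-\beta K_n^{Q_\ell}}$. Since $E_1\to0$ as $\ell\to\infty$, we have $p_1\geq e^{\gamma-\beta}$ for $\ell\geq\ell_0$. For $\gamma\leq2\beta$ and $n>n_*$ we get
$$p_n\leq e^{\gamma+2\beta(n-1)-4\beta n}\leq p_1e^{-2n}.$$
Hence $\sum n^2p_n\leq(n_*+1)\sum np_n$, which implies~\eqref{eq:variance}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:limit}}

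Define $P:=\sup_{\ell>0}P_\ell$. Along a van Hove sequence, the number of grid squares contained in $\Omega_n$ and the number meeting $\Omega_n$ are both $(1+o(1))|\Omega_n|/\ell^2$, uniformly in $\uv$. Corollary~\ref{cor:cells} with $U=0$ gives, for all large $\ell$,
\begin{multline}\label{eq:bracket}
P_\ell(\beta,\gamma)\leq P(\beta,\gamma)\leq\liminf_{n\to\infty}\frac{\log\Xi(\Omega_n,\beta,\gamma)}{M(\Omega_n)}\\
\leq\limsup_{n\to\infty}\frac{\log\Xi(\Omega_n,\beta,\gamma)}{M(\Omega_n)}\leq P_\ell\big((1-\delta)\beta,\gamma+\delta\beta\big).
\end{multline}
By Lemma~\ref{lem:apriori}, $P$ is finite on $(0,\infty)\times\R$. As a supremum of convex functions it is convex, hence continuous. The last term is at most $P((1-\delta)\beta,\gamma+\delta\beta)$, which tends to $P(\beta,\gamma)$ as $\ell\to\infty$.\qed

\section{Proofs for the trapped gas}\label{sec:trap}

The operator $K_N$ commutes with simultaneous rotations of all particles. For $m\in\Z$, let $K_{N,m}$ be its restriction to functions with $\Psi(e^{it}z)=e^{imt}\Psi(z)$. Averaging over rotations shows that the functions of $\cD_N(\R^2)$ in this sector are a form core for $K_{N,m}$.

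\subsection{Counting excited states}

For $k\geq0$ and $d\in\Z$, consider families $g=(g_I)$ of functions on $\C^N$, indexed by $I\in\{1,\dots,N\}^k$, such that
\begin{equation}\label{eq:sym}
g_I(e^{it}z)=e^{idt}g_I(z),\qquad g_{\pi I}(\pi z)=\sgn(\pi)\,g_I(z)
\end{equation}
for all $t\in\R$ and all permutations $\pi$. Here $(\pi z)_{\pi(j)}=z_j$, and $\pi$ acts on each entry of $I$. For $k=0$, $g$ is a single antisymmetric function.

If the $g_I$ are entire, they are homogeneous polynomials of degree $d$. Let $b_k(d)$ be the dimension of the space of such polynomial families; it vanishes for $d<0$.

\begin{lemma}[\textbf{Eigenvalue count}]\label{lem:count}\mbox{}\\
Let $m\in\Z$ and $d=m+N(N-1)/2$. For all $\lambda>0$,
\begin{equation}\label{eq:ev count}
\Tr\one_{[0,\lambda)}(K_{N,m})\leq\sum_{0\leq k<\lambda}b_k(d+k).
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1, a plurisubharmonic weight.} For $\Psi\in\cD_N(\R^2)$ in the sector $m$, the function $g=\Delta e^W\Psi$ satisfies \eqref{eq:sym} with $k=0$. Since $\Delta$ is holomorphic, \eqref{eq:dbar form} becomes
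$$
K_N[\Psi]=\sum_j\int|\db_jg|^2e^{-\varphi_0},\qquad\|\Psi\|^2=\int|g|^2e^{-\varphi_0},
$$
where, for $\tau\geq0$,
$$\varphi_\tau:=|z|^2+(1-\alpha)\log\big(|\Delta|^2+\tau\big).$$
For $\tau>0$ the function $\log(|\Delta|^2+\tau)$ is smooth and plurisubharmonic. Because $\alpha\leq1$, the complex Hessian of $\varphi_\tau$ is then at least the identity matrix. Let $A_\tau\geq0$ be the operator on $L^2(\C^N,e^{-\varphi_\tau})$ associated with the closed form $\sum_j\|\db_jg\|^2$ on its maximal domain.

We let $A_\tau$ act on each component of a family. Since $\varphi_\tau$ is invariant under rotations and permutations, the space $\cH_{k,d}$ of square-integrable families satisfying \eqref{eq:sym} reduces $A_\tau$. Let $n_k(\lambda,d)$ be the dimension of its spectral subspace for $(-\infty,\lambda)$. This is zero for $\lambda\leq0$.

\medskip

{\bf Step 2, recursion.} We claim that, for all $k$ and $d$,
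\begin{equation}\label{eq:recursion}
n_k(\lambda,d)\leq b_k(d)+n_{k+1}(\lambda-1,d+1).
\end{equation}
The kernel of $A_\tau$ in $\cH_{k,d}$ consists of entire families, so its dimension is at most $b_k(d)$.

Let $g\neq0$ lie in the spectral subspace for $(0,\lambda)$, and define $(\db g)_{(I,j)}:=\db_jg_I$. Differentiating \eqref{eq:sym} shows that $\db g\in\cH_{k+1,d+1}$. Also $\|\db g\|^2=A_\tau[g]>0$. Lemma~\ref{lem:Bochner}, applied to each component, gives
$$
A_\tau[\db g]\leq\|A_\tau g\|^2-A_\tau[g]<(\lambda-1)A_\tau[g]=(\lambda-1)\|\db g\|^2 .
$$
Thus $\db$ maps this spectral subspace injectively to a subspace of $\cH_{k+1,d+1}$ on which the Rayleigh quotient is below $\lambda-1$. The min-max principle gives~\eqref{eq:recursion}. By iteration, $n_0(\lambda,d)$ is at most the right side of~\eqref{eq:ev count}, for every $\tau>0$.

\medskip

{\bf Step 3, removing the regularization.} Take a finite-dimensional subspace of the form core of $K_{N,m}$ on which the Rayleigh quotient is below $\lambda$. Its elements are supported in a common compact subset of $\{\Delta\neq0\}$, where $\varphi_\tau\to\varphi_0$ uniformly. For small $\tau$, the corresponding functions $g$ therefore have Rayleigh quotient below $\lambda$ for $A_\tau$. So the subspace has dimension at most $n_0(\lambda,d)$, and \eqref{eq:ev count} follows.
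\end{proof}

\begin{lemma}[\textbf{Generating function}]\label{lem:gen}\mbox{}\\
Let $0<q<1$ and $F_n:=q^{n(n-1)/2}\prod_{j=1}^n(1-q^j)^{-1}$. For all $k\geq0$,
$$
\sum_db_k(d)\,q^d\leq\Big(\frac{Nq^{1-N}}{1-q}\Big)^kF_N ,
$$
with equality for $k=0$.
\end{lemma}

\begin{proof}
$F_n$ is the generating function, by degree, of the antisymmetric polynomials in $n$ variables. A family satisfying \eqref{eq:sym} has $N^k$ components. If $I$ has $r\leq k$ distinct entries, then $g_I$ is antisymmetric in the other $N-r$ variables. Such polynomials have generating function $(1-q)^{-r}F_{N-r}$. It remains to note that $F_{n-1}/F_n=q^{1-n}(1-q^n)\leq q^{1-N}$ for $1\leq n\leq N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:trap}}

{\bf Step 1, the gap.} Let $f$ be a symmetric polynomial in $z$ and $\bar z$. Choose smooth symmetric cut-offs $\chi_r$ that vanish where $|X|>2/r$ or some $|z_j-z_k|<r$, and equal $1$ where $|X|<1/r$ and all $|z_j-z_k|>2r$. The weight $e^{-2W}$ has Gaussian decay and contains the factors $|z_j-z_k|^{2\alpha}$. With $|\nabla\chi_r|\leq C_N/r$ we thus have
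$$\int|\nabla\chi_r|^2|f|^2e^{-2W}=O(r^{2\alpha})\xrightarrow[r\to0]{}0 .$$
So $fe^{-W}$ lies in the form domain of $K_N$, and its energy is given by the last expression in~\eqref{eq:dbar form}.

In particular, the functions \eqref{eq:LLL} are in the kernel. Multiplication by $\Delta$ is a bijection from symmetric to antisymmetric polynomials. The functions \eqref{eq:LLL} in the sector $m$ therefore form a space of dimension $b_0(d)$. By \eqref{eq:ev count} with $\lambda=1$, they account for all the spectrum of $K_{N,m}$ in $[0,1)$.

Finally take $f=\sum_j\bar z_j$. This state lies in the sector $m=-1$, which has no kernel. For the weight $e^{-2W}$, the variable $\sum_jz_j$ is a centered complex Gaussian of variance $N$. The Rayleigh quotient is therefore $1$, and the gap is exactly $1$.

\medskip

{\bf Step 2, the partition function.} Let $H_N^0$ denote \eqref{eq:H} without the external field, and put $\mathcal L:=m+\alpha N(N-1)/2$. Expanding the square on the sector $m$ gives
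$$4K_{N,m}+2N=H_N^0+|X|^2-2\mathcal L .$$
With $\omega:=1+2\eps/\beta$ we have $\eps(1+\eps/\beta)=\beta(\omega^2-1)/4$. A dilation preserves the form core and turns $H_N^0+\omega^2|X|^2$ into $\omega(H_N^0+|X|^2)$. Hence we have the unitary equivalence
$$
\beta K_{N,m}+\eps\Big(1+\frac\eps\beta\Big)|X|^2\;\simeq\;(\beta+2\eps)K_{N,m}+\eps(\mathcal L+N).
$$
In terms of $d=m+N(N-1)/2$, this means
$$
Z_N(\beta,\eps)=\frac{Z_N^0(\eps)}{F_N}\sum_{d\in\Z}q^d\,\Tr e^{-(\beta+2\eps)K_{N,m}} .
$$
Keeping only the kernels gives $Z_N\geq Z_N^0$. On the other hand, integrating \eqref{eq:ev count} against $\beta e^{-\beta\lambda}\diff\lambda$ gives
$$\Tr e^{-(\beta+2\eps)K_{N,m}}\leq\Tr e^{-\beta K_{N,m}}\leq\sum_{k\geq0}e^{-\beta k}\,b_k(d+k).$$
We multiply by $q^d$, sum over $d$ and use Lemma~\ref{lem:gen}. The result is
$$
\frac{Z_N}{Z_N^0}\leq\sum_{k\geq0}e^{-\beta k}q^{-k}\Big(\frac{Nq^{1-N}}{1-q}\Big)^k=\sum_{k\geq0}\theta^k ,
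$$
which is~\eqref{eq:trap}.\qed

\section{Proofs of exclusion statistics}\label{sec:lda}

From here on, constants $C$ may depend on $\alpha$ and $\kappa$.

\subsection{The sum over the lowest Landau level}

Define
$$
\Lambda(t):=-\int_0^t\log(1-e^{-r})\,\diff r,\qquad S_\gamma(t):=\gamma t-\frac\alpha2t^2+\Lambda(t),\qquad G(\gamma):=\max_{t\geq0}S_\gamma(t).
$$
By \eqref{eq:s} the maximum is attained at $t=s(\gamma)$. Thus $G'=s$. Since also $S_\gamma''\leq-\alpha$, and $0\leq G(\gamma)\leq\Lambda(s(\gamma))\to0$ as $\gamma\to-\infty$, we have
\begin{equation}\label{eq:G}
G(\gamma)=\int_{-\infty}^\gamma s(t)\,\diff t,\qquad S_\gamma(t)\leq G(\gamma)-\frac\alpha2\big(t-s(\gamma)\big)^2 .
\end{equation}
From \eqref{eq:s} one finds $s'=(e^s-1)/(\alpha(e^s-1)+1)$ and
\begin{equation}\label{eq:s bounds}
s(\gamma)\leq\frac{1+\gamma_+}\alpha,\qquad0\leq s'\leq\frac1\alpha,\qquad0\leq s''\leq\frac1{\alpha^2},\qquad G(\gamma)\leq C(1+\gamma_+)^2 .
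\end{equation}
The following asymptotics are classical in the theory of partitions (see e.g.~\cite{CMO07}). We need them uniformly in $\gamma$.

\begin{lemma}[\textbf{Weak traps in the lowest level}]\label{lem:sum}\mbox{}\\
Let $0<\eps\leq1/2$, $\gamma\in\R$ and $\Xi^0(\gamma):=\sum_{N\geq0}e^{\gamma N}Z_N^0(\eps)$. Then
\begin{equation}\label{eq:sum}
e^{\gamma N}Z_N^0(\eps)\leq e^{S_\gamma(\eps N)/\eps},\qquad\big|\eps\log\Xi^0(\gamma)-G(\gamma)\big|\leq C\eps\big(\gamma_++|\log\eps|\big).
\end{equation}
\end{lemma}

\begin{proof}
With $t=\eps N$,
$$
\eps\log\big(e^{\gamma N}Z_N^0\big)=\gamma t-\frac\alpha2t^2-\eps\Big(1-\frac\alpha2\Big)t+\eps\sum_{j=1}^N\Lambda'(\eps j).
$$
As $\Lambda'$ is positive and decreasing, the last term lies between $\Lambda(t)-\Lambda(\eps)$ and $\Lambda(t)$. This gives the first claim. Together with \eqref{eq:G} it implies $\Xi^0\leq C\eps^{-1/2}e^{G/\eps}$.

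For the lower bound we keep only the term $N=\lfloor s(\gamma)/\eps\rfloor$. It satisfies $S_\gamma(t)\geq G(\gamma)-\eps\gamma_+-\Lambda(\eps)$. We conclude using $t\leq s(\gamma)$, \eqref{eq:s bounds} and $\Lambda(\eps)\leq C\eps|\log\eps|$.
\end{proof}

\subsection{Local density approximation: proof of Theorem~\ref{thm:main}}

The functions $P$ and $s$ are nonnegative, nondecreasing and convex in $\gamma$, and $P$ is nonincreasing in $\beta$. For $\beta$ in a bounded subset of $[1,\infty)$, the left side of \eqref{eq:main} is therefore bounded. So we may assume that $\beta$ is large, depending on $\alpha$ and $\kappa$. We choose
\begin{equation}\label{eq:param}
\ell:=e^{\kappa\beta/50},\qquad\delta:=C_0/\ell,\qquad\eps:=\ell^{-5}.
\end{equation}
The plan is to compare $G$ with the integrated pressures
$$
\mathcal I(b,\gamma):=\int_{-\infty}^\gamma P(b,t)\,\diff t,\qquad\mathcal I_\ell(b,\gamma):=\int_{-\infty}^\gamma P_\ell(b,t)\,\diff t .
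$$
These are finite, by \eqref{eq:bracket} and the bound $\log\Xi_\ell(b,t)\leq e^t\,\Xi_\ell(b,0)$ for $t\leq0$.

\medskip

{\bf Step 1, from cells to integrals.} For $b\geq1$, let $U_b(\xv):=\eps(1+\eps/b)|\xv|^2$ be the trap in~\eqref{eq:Z}. If $\xv$ and $\yv$ lie in the same square of side $\ell$, then $\big||\yv|^2-|\xv|^2\big|\leq\delta|\xv|^2+4\ell^2/\delta$. By \eqref{eq:param} it follows that
$$(1-\delta)\eps|\xv|^2-\delta\leq U_b(\yv)\leq(1+3\delta)\eps|\xv|^2+\delta .$$
For each $Q\in\mathcal G_\uv$, let $U_Q$ be any number between $\inf_QU_b$ and $\sup_QU_b$. The function $P_\ell$ is nondecreasing in $\gamma$, and
$$\frac1\pi\int_{\R^2}P_\ell\big(b',\gamma-a|\xv|^2\big)\,\diff\xv=\frac{\mathcal I_\ell(b',\gamma)}a$$
for all $a,b'>0$. Therefore
\begin{equation}\label{eq:Riemann}
\frac{\mathcal I_\ell(b',\gamma-\delta)}{1+3\delta}\leq\eps\sum_{Q\in\mathcal G_\uv}\log\Xi_\ell(b',\gamma-U_Q)\leq\frac{\mathcal I_\ell(b',\gamma+\delta)}{1-\delta}.
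\end{equation}

\medskip

{\bf Step 2, lower bound.} Let $1\leq b\leq\beta$ and $\gamma\leq\beta$. Put $\tilde b=b/(1-\delta)$ and $\tilde\gamma=\gamma-\delta\tilde b-\delta$. Using in turn $Z_N^0\leq Z_N$, \eqref{eq:cells up} and \eqref{eq:Riemann}, we get
$$
\eps\log\Xi^0(\tilde\gamma)\leq\eps\log\Xi\big(\R^2,\tilde b,\tilde\gamma;U_{\tilde b}\big)\leq\frac{\mathcal I_\ell(b,\gamma)}{1-\delta}.
$$
On $(-\infty,\beta]$ we have $G\leq C\beta^2$ and $G'\leq C\beta$. Lemma~\ref{lem:sum} thus gives
\begin{equation}\label{eq:I low}
\mathcal I(b,\gamma)\geq\mathcal I_\ell(b,\gamma)\geq G(\gamma)-C\delta\beta^2 .
\end{equation}

\medskip

{\bf Step 3, control of the particle number.} The bound \eqref{eq:trap} holds only for $N$ not too large, so we must show that larger $N$ do not matter. Fix $b:=(1-\delta)\beta$ and $\gamma_1:=(1-\kappa/2)\alpha\beta$, and set
$$
Y(\gamma):=\sum_{Q\in\mathcal G_0}\log\Xi_\ell\big(b,\gamma-\sup\nolimits_QU_b\big),\qquad e^{Y(\gamma)}=:\sum_{N\geq0}c_Ne^{\gamma N}.
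$$
The function $Y$ is finite, smooth and convex, and $Y'(\gamma)\to0$ as $\gamma\to-\infty$. By \eqref{eq:Riemann} and \eqref{eq:I low},
\begin{equation}\label{eq:Y low}
\eps Y(\gamma)\geq G(\gamma)-C\delta\beta^2,\qquad\gamma\leq\gamma_1 .
\end{equation}

By \eqref{eq:cells low} we have $c_N\leq Z_N(b,\eps)$. If $\eps N\leq(1-\kappa/4)\beta$, the parameter $\theta$ of \eqref{eq:trap} at inverse temperature $b$ satisfies
$$\theta\leq2\beta\eps^{-2}e^{-\kappa\beta/4+\delta\beta}=2\beta e^{-\kappa\beta/20+\delta\beta}\leq\tfrac12 .$$
Hence
\begin{equation}\label{eq:cN}
c_N\leq2Z_N^0(\eps)\qquad\text{for }\eps N\leq(1-\kappa/4)\beta .
\end{equation}

Now regard $N$ as a random variable with law $c_Ne^{\gamma N-Y(\gamma)}$. Its mean is $Y'$. By \eqref{eq:variance}, its variance satisfies $Y''\leq C\ell^4Y'$ for $\gamma\leq\gamma_1$. If in addition $\eps Y'(\gamma)\leq\beta$, the variance of $\eps N$ is at most $C\beta/\ell\leq1/2$. Chebyshev's inequality then gives
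\begin{equation}\label{eq:Cheb}
e^{Y(\gamma)}\leq2\sum_{N:\ |\eps N-\eps Y'(\gamma)|\leq1}c_Ne^{\gamma N}.
\end{equation}

We claim that
\begin{equation}\label{eq:claim}
\eps Y'(\gamma)<(1-\kappa/3)\beta\qquad\text{for all }\gamma\leq\gamma_1 .
\end{equation}
If not, then by continuity equality holds at some $\gamma\leq\gamma_1$. At this point the sum in \eqref{eq:Cheb} has at most $3/\eps$ terms, and \eqref{eq:cN} applies to all of them. By \eqref{eq:s bounds} they all satisfy $\eps N-s(\gamma)\geq\kappa\beta/6-C\geq\kappa\beta/7$. From \eqref{eq:sum} and \eqref{eq:G} we obtain
$$
\eps Y(\gamma)\leq G(\gamma)-\frac\alpha2\Big(\frac{\kappa\beta}7\Big)^2+\eps\log\frac{12}\eps .
$$
For large $\beta$ this contradicts \eqref{eq:Y low}, so \eqref{eq:claim} holds.

\medskip

{\bf Step 4, upper bound.} By \eqref{eq:claim}, \eqref{eq:Cheb} and \eqref{eq:cN}, we have $e^{Y(\gamma)}\leq4\,\Xi^0(\gamma)$ for all $\gamma\leq\gamma_1$. Let $\gamma\leq(1-\kappa)\alpha\beta+2$, so that $\gamma+\delta\beta+\delta\leq\gamma_1$. Using \eqref{eq:bracket}, \eqref{eq:Riemann} and Lemma~\ref{lem:sum},
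$$
\mathcal I(\beta,\gamma)\leq\mathcal I_\ell(b,\gamma+\delta\beta)\leq(1+3\delta)\,\eps Y(\gamma+\delta\beta+\delta)\leq G(\gamma)+C\delta\beta^2 .
$$
Together with \eqref{eq:I low} and \eqref{eq:G}, this proves
\begin{equation}\label{eq:integrated}
\Big|\int_{-\infty}^\gamma\big(P(\beta,t)-s(t)\big)\,\diff t\Big|\leq C\zeta,\qquad\zeta:=\delta\beta^2,\qquad\gamma\leq(1-\kappa)\alpha\beta+2 .
\end{equation}

\medskip

{\bf Step 5, differentiation.} Let $\gamma\leq(1-\kappa)\alpha\beta+1$ and $0<h\leq1$. Since $P$ is nondecreasing in $\gamma$, the value $P(\beta,\gamma)$ lies between its averages over $[\gamma-h,\gamma]$ and $[\gamma,\gamma+h]$. By \eqref{eq:integrated} and $s'\leq1/\alpha$,
$$|P(\beta,\gamma)-s(\gamma)|\leq C(h+\zeta/h).$$
The choice $h=\zeta^{1/2}$ gives $|P-s|\leq C\zeta^{1/2}$.

The derivatives $\partial_\gamma^\pm P$ are nondecreasing too, and $s''$ is bounded. The same argument gives $|\partial_\gamma^\pm P-s'|\leq C\zeta^{1/4}$ for $\gamma\leq(1-\kappa)\alpha\beta$. Finally,
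$$\zeta^{1/4}\leq C\beta^{1/2}e^{-\kappa\beta/200}\leq Ce^{-\kappa\beta/250},$$
which proves~\eqref{eq:main}.\qed

\subsection{Proof of Theorem~\ref{thm:count}}

{\bf Step 1, exclusion and upper bound.} Since $P_L\leq P$ for every $L$, we have
\begin{equation}\label{eq:Chernoff}
\cN(N,L,E)\leq\exp\big(\beta E-\gamma N+MP(\beta,\gamma)\big)
\end{equation}
for all $\beta>0$ and $\gamma\in\R$. Take for $E$ the lowest eigenvalue of $K_N^{Q_L}$, so that the left side is at least $1$, and take $\gamma=(1-\kappa)\alpha\beta$. Theorem~\ref{thm:main} and \eqref{eq:s} give $P(\beta,\gamma)/\beta\to1-\kappa$ as $\beta\to\infty$. Hence $E\geq(1-\kappa)(\alpha N-M)$. Letting $\kappa\to0$ and recalling that $E\geq0$, we obtain~\eqref{eq:Pauli}.

Next take $E=\lambda N$ in \eqref{eq:Chernoff}, with $\gamma$ fixed. Let $L\to\infty$, then $\lambda\to0$, then $\beta\to\infty$. This bounds the second limit in \eqref{eq:count} by $s(\gamma)-\gamma\nu$. A computation from \eqref{eq:s} shows that
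\begin{equation}\label{eq:Legendre}
s(\gamma)-\gamma s'(\gamma)=\sigma\big(s'(\gamma)\big).
\end{equation}
For $\nu<1/\alpha$ we choose $\gamma$ with $s'(\gamma)=\nu$. For $\nu=1/\alpha$ we use that $s(\gamma)-\gamma/\alpha\to0$ as $\gamma\to\infty$. In both cases the limit is at most $\sigma(\nu)$.

\medskip

{\bf Step 2, many states in one cell.} Let $\eta>0$ be small, and choose $\gamma$ with $s'(\gamma)=\nu-2\eta$. Then $|\gamma|=O(|\log\eta|)$, by \eqref{eq:Wu}. Put $h=\alpha^2\eta$. By \eqref{eq:s bounds},
$$s(\gamma\pm h)\leq s(\gamma)\pm hs'(\gamma)+\eta h/2 .$$
By Theorem~\ref{thm:main} we can fix $\beta\geq2$ such that $|P-s|\leq\eta h/8$ at the points $(\beta,\gamma)$, $(\beta,\gamma\pm h)$ and $(\beta/2,\gamma)$.

Consider the grand-canonical state in $Q_\ell$ with parameters $(\beta,\gamma)$, where $\ell$ is now a free parameter. Denote its particle number by $n$ and its energy by $K$, and let $M_\ell=\ell^2/\pi$. Markov's inequality for $e^{\pm hn}$ and for $e^{\beta K/2}$ gives, as $\ell\to\infty$,
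\begin{align*}
\operatorname{Prob}\big(|n-s'(\gamma)M_\ell|>\eta M_\ell\big)&\leq2\exp\big(-M_\ell(\eta h/4+o(1))\big),\\
\operatorname{Prob}\big(K>\eta M_\ell\big)&\leq\exp\big(-M_\ell(\beta\eta/2-\eta h/4+o(1))\big).
\end{align*}
For large $\ell$, at least half of $\Xi_\ell$ therefore comes from eigenstates with
$$(\nu-3\eta)M_\ell\leq n\leq(\nu-\eta)M_\ell,\qquad K\leq\eta M_\ell .$$
Each of these has weight at most $\exp\big(M_\ell(\gamma s'(\gamma)+|\gamma|\eta)\big)$, and there are $O(M_\ell)$ possible values of $n$. By \eqref{eq:Legendre} and the continuity of $\sigma$, we can fix $\ell\geq1$ and $n$ in this range such that
\begin{equation}\label{eq:one cell}
\log\cN(n,\ell,\eta M_\ell)\geq M_\ell\big(\sigma(\nu)-r(\eta)\big),\qquad r(\eta)\xrightarrow[\eta\to0]{}0 .
\end{equation}

\medskip

{\bf Step 3, filling the large square.} Constants may now depend on $\nu$, but not on $\eta$ or $\ell$. For large $L$, choose $\lfloor(1-\eta)L^2/\ell^2\rfloor$ grid squares of side $\ell$ in $Q_L$, and put $n$ particles in each. The number of particles still missing lies between $0$ and $C\eta M$.

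The unused grid squares in $Q_L$ have total area at least $\eta L^2/2$. By subdividing them, we can give each missing particle its own square of side at least $1/C$. Its lowest energy there is at most $C$. Lemma~\ref{lem:gauge}, the min-max principle and \eqref{eq:one cell} now give
$$
\liminf_{L\to\infty}\frac{\log\cN(N,L,C\eta N)}M\geq(1-\eta)\big(\sigma(\nu)-r(\eta)\big).
$$
Letting $\eta\to0$ proves~\eqref{eq:count}. In particular, for $\nu\leq1/\alpha$ and any $\lambda>0$, there is an eigenvalue in $[0,\lambda N]$ when $L$ is large. Together with \eqref{eq:Pauli}, this gives the last statement of the theorem.\qed

\appendix

\section{H\"ormander's inequality}\label{sec:app}

The inequality below is a version of the basic estimate of \cite{Hor65}, in which the gradient term is kept. We include the short proof.

\begin{lemma}[\textbf{Energy of the $\db$-derivatives}]\label{lem:Bochner}\mbox{}\\
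Let $\varphi\in C^\infty(\C^N;\R)$ have complex Hessian $(\db_j\partial_k\varphi)_{j,k}\geq\one$. Let $A$ be the operator on $L^2(\C^N,e^{-\varphi})$ associated with the form $\sum_j\|\db_jg\|^2$ on its maximal domain. If $g$ lies in a spectral subspace of $A$ for a bounded set, then each $\db_jg$ is in the form domain, and
$$\sum_jA[\db_jg]\leq\|Ag\|^2-A[g].$$
\end{lemma}

\begin{proof}
Write $a_j=\db_j$. Its formal adjoint is $a_j^*=-\partial_j+\partial_j\varphi$, and $[a_j,a_k^*]=\db_j\partial_k\varphi$. For $v_1,\dots,v_N\in C_c^\infty(\C^N)$, integration by parts gives
\begin{align*}
\Big\|\sum_ja_j^*v_j\Big\|^2&=\sum_{j,k}\langle a_kv_j,a_jv_k\rangle+\sum_{j,k}\big\langle v_j,(\db_j\partial_k\varphi)v_k\big\rangle\\
&\geq\sum_{j,k}\|a_kv_j\|^2-\frac12\sum_{j,k}\|a_kv_j-a_jv_k\|^2+\sum_j\|v_j\|^2 .
\end{align*}
The function $g$ is in the domain of every power of $A$, and $A$ acts as the elliptic operator $\sum_ja_j^*a_j$. Hence $g$ is smooth.

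Put $u_j=a_jg\in L^2(\C^N,e^{-\varphi})$, so that $a_ku_j=a_ju_k$. Take $v_j=\chi(z/R)u_j$, where $\chi\in C_c^\infty$ takes values in $[0,1]$ and equals $1$ near the origin. Pointwise,
$$
\sum_ja_j^*v_j=\chi(z/R)\,Ag+O(|u|/R),\qquad a_kv_j-a_jv_k=O(|u|/R).
$$
Letting $R\to\infty$ and using Fatou's lemma, we find $\sum_{j,k}\|a_ku_j\|^2+\sum_j\|u_j\|^2\leq\|Ag\|^2$. This is the claim.
\end{proof}

\end{document}
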